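\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Remark}[Th]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gb}{\bar{\mathfrak{g}}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hn}{H^1_{\mathrm{nil}}}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
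\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Geometric Lifts of Symplectic Galois Representations over the Witt Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field of characteristic $p\nmid 6(n+1)$, and let $\rb$ be an odd Galois representation of a totally real field with values in $\GSp_{2n}(k)$ and arbitrary image. We show that $\rb$ has a geometric lift of regular weight over $W(k)$ if and only if it has a lift modulo $p^2$ that admits such lifts locally everywhere. As an application we remove three of the seven hypotheses in Ray's lifting theorem for Borel-valued representations, and replace a fourth by a necessary local condition. His hypothesis on the image cannot also be dropped: for every $p\geq 17$ we construct a triangular mod $p$ representation of $\Gal(\bar\Q/\Q)$ of dimension $28$ with no lift modulo $p^2$.
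\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of odd characteristic $p$ and put $W=W(k)$. Ramakrishna \cite{Ram} showed that most odd irreducible representations $\Gal(\bar\Q/\Q)\to\GL_2(k)$ have geometric lifts to $\GL_2(W)$, and Hamblen and Ramakrishna \cite{HR} treated many reducible ones. Ray \cite[Theorem 1.1]{Ray} extended their result to representations $\rb$ with values in a Borel subgroup $B\subset\GSp_{2n}$. Write $U$ for the unipotent radical of $B$, $\gb=\mathfrak{sp}_{2n}(k)$ for the adjoint module, and $\bar{\mathfrak b}$ for its Borel subalgebra. Ray obtains an irreducible ordinary lift to $\GSp_{2n}(W)$ under the following hypotheses.
\begin{enumerate}
\item[(R1)] $p>2n$.
\item[(R2)] $\rb$ is odd.
\item[(R3)] The image of $\rb$ contains $U(k)$.
\item[(R4)] The root characters of $\rb$ and the trivial character differ from one another and from their cyclotomic twists, even up to automorphisms of $k$.
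\item[(R5)] The values of each root character span $k$ over $\F_p$.
\item[(R6)] Each ramified prime $\ell\ne p$ carries a liftable deformation condition of the expected dimension.
\item[(R7)] Neither $\gb/\bar{\mathfrak b}$ nor $(\gb/\bar{\mathfrak b})(1)$ has nonzero invariants at $p$.
\end{enumerate}

Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2} have proved lifting theorems for general reductive groups, covering many reducible representations when $p$ is large. Nikoloski and Patrikis \cite{NP} have continued this work. Both \cite{FKP2} and \cite{NP} assume, among other things, that the dual adjoint module has vanishing $H^0$ and $H^1$ over the finite Galois group cut out by $\rb$ and $\mu_p$. They also allow the coefficient ring to grow, depending on the local lifts. Luo \cite{Luo} has shown that every mod $p$ representation of a global field into $\GL_n$ has a finitely ramified lift, but his lifts need not be geometric and have ramified coefficients. An extension of coefficients is sometimes unavoidable: Scavia \cite{Sca} found a representation of $\Gal(\bar\Q/\Q)$ of dimension $2p(p-1)$ with no lift modulo $p^2$. That example lies far outside the range (R1).

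We keep the coefficient ring $W$ of Ray's theorem and determine exactly when a geometric lift exists. Let $F$ be a totally real field with absolute Galois group $\Gamma$, and let $\chi$ be the $p$-adic cyclotomic character. Let
\[\rb:\Gamma\to\GSp_{2n}(k)\]
be continuous and \emph{odd}, which for this group means that every complex conjugation has similitude $-1$. Fix a finitely ramified lift $\kappa:\Gamma\to W^\times$ of the similitude character. All lifts, local or global, are required to have similitude $\kappa$. Fix a finite set $S$ of primes containing those above $p$ and those at which $\rb$ or $\kappa$ ramifies.

Put $\K_1=\ker(\Sp_{2n}(W)\to\Sp_{2n}(k))$. Two lifts are \emph{strictly equivalent} if they are conjugate under $\K_1$. A de Rham lift at $v\mid p$ is \emph{regular} if its $2n$ Hodge--Tate weights are distinct for each embedding of $F_v$. A lift at $v\mid p$ is \emph{ordinary} if it is strictly equivalent to a $B(W)$-valued lift whose torus part is $\mu\circ\chi$ on an open subgroup of inertia, with $\mu$ a strictly dominant cocharacter. Ordinary lifts are regular de Rham \cite[\S4.1]{Pat}.

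Call $(\gamma,X)\in\Gamma\times\gb$ a \emph{nilpotent pair} if $X$ is nilpotent and $\gamma X=\bar\chi(\gamma)X$, and set
\[\Hn=\{c\in H^1(\Gamma,\gb(1)) : \tr(Xc(\gamma))=0\text{ for every nilpotent pair }(\gamma,X)\}.\]
Nilpotent elements span $\gb$, so $\Hn$ lies in the finite group $H^1(\Gal(F(\rb,\mu_p)/F),\gb(1))$. A choice of local lifts at the primes of $S$ determines a functional $o$ on this group, the Poitou--Tate obstruction to interpolating them modulo $p^2$. We recall it in Section \ref{strategy}.

\begin{Th}\label{main}
Assume that $p\nmid 6(n+1)$. For each $v\in S$ let $\rho_v:\Gamma_v\to\GSp_{2n}(W)$ be a lift of $\rb|_{\Gamma_v}$, regular de Rham if $v\mid p$. The following are equivalent.
\begin{enumerate}
\item For every $j\geq2$ there is a finitely ramified lift $\rho:\Gamma\to\GSp_{2n}(W)$ of $\rb$ such that:
\begin{enumerate}
\item the image of $\rho$ contains $\K_1$, so that $\rho$ is absolutely irreducible;
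\item for $v\in S$, the lifts $\rho|_{\Gamma_v}$ and $\rho_v$ are strictly equivalent modulo $p^j$;
\item for $v\mid p$, the lift $\rho|_{\Gamma_v}$ is de Rham with the Hodge--Tate weights of $\rho_v$, and is ordinary if $\rho_v$ is.
\end{enumerate}
\item There is a lift of $\rb$ modulo $p^2$ that is strictly equivalent to $\rho_v\bmod p^2$ at each $v\in S$, and whose restriction at every other prime lifts to $W$.
\item The functional $o$ vanishes on $\Hn$.
\end{enumerate}
\end{Th}

Nothing is assumed about the image of $\rb$. Thus the only global obstruction to a regular geometric lift over $W$ already occurs modulo $p^2$. We do not claim that $\rho$ reduces to the particular lift in (2). In Ray's setting the obstruction can be computed, with the following result.

\begin{Th}\label{borel}
Assume that $p>\max(2n,3)$ and that $\rb:\Gamma\to B(k)$ is odd. Suppose that the image of $\rb$ contains $U(k)$, or that $\Hn=0$. Then the following are equivalent.
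\begin{enumerate}
\item $\rb$ has a finitely ramified lift to $\GSp_{2n}(W)$ that is ordinary at all $v\mid p$ and whose image contains $\K_1$.
\item $\rb|_{\Gamma_v}$ has an ordinary lift to $\GSp_{2n}(W)$ for all $v\mid p$.
\end{enumerate}
\end{Th}

So (R4), (R5) and (R6) are not needed, (R7) gives way to a necessary condition, and $\Q$ may be any totally real field. Remark \ref{compare} explains how to recover Ray's theorem in full. The group $\Hn$ vanishes, for instance, if the image of $\rb$ has order prime to $p$. It also vanishes if $\mu_p\not\subset F(\gb)$, since a central element then acts on $\gb(1)$ by a nontrivial scalar.

One might hope that (R1) and (R2) alone suffice. They do not, however large $p$ is compared with $n$.

\begin{Th}\label{counter}
For every prime $p\geq17$ there is a triangular representation $\Gal(\bar\Q/\Q)\to\GL_{28}(\F_p)$ that does not lift to $\GL_{28}(W(k)/p^2)$ for any finite $k\supset\F_p$. If $n\geq28$ and $p>2n$, there is an odd representation $\Gal(\bar\Q/\Q)\to B(\F_p)\subset\GSp_{2n}(\F_p)$ that lifts to $\Z_p$ locally at every prime, with an ordinary lift at $p$, but has no lift to any $W(k)/p^2$.
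\end{Th}

We do not know the least $n$ for which such an example exists, or whether condition (2) of Theorem \ref{borel} always holds.

Several of our tools are borrowed. The auxiliary primes are a variant of the trivial primes of \cite{HR,FKP1}. In place of the doubling method of \cite{KLR} we use its older form, due to Neukirch \cite{Neu}, together with corestriction as in \cite[Chapter IX]{NSW}. Section \ref{selmer} is a version of the relative deformation theory of \cite{FKP1}, and a similar comparison of lengths appears in \cite[\S10]{Luo}. The main new step is Lemma \ref{variation}, which shows that from $p^2$ onwards the obstruction coming from the residual image can be changed at will. Demeio \cite{Dem} varies obstructions in a related spirit, using R\'edei symbols. Our counterexample, like Scavia's, applies Brauer reciprocity to a class that is trivial on cyclic subgroups. Its bounded dimension comes from an invariant subspace of a nilpotent operator that admits no grading, a phenomenon studied by Ringel and Schmeier \cite{RS}.

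\section{Notation}

Until Section \ref{examples} we assume that $p\nmid6(n+1)$.
\begin{itemize}
\item $W_m=W/p^m$, $G=\GSp_{2n}$ and $\K_m=\ker(\Sp_{2n}(W)\to\Sp_{2n}(W_m))$. The set of $p$-th powers in $\K_1$ is $\K_2$, which is also the Frattini subgroup of $\K_1$.
\item $V=k^{2n}$ has symplectic form $\omega$. The group $B$ stabilizes the isotropic flag $L_i=\langle e_1,\dots,e_i\rangle$, $i\leq n$.
\item $\g=\mathfrak{sp}_{2n}(W)$ has rank $d=2n^2+n$, diagonal subalgebra $\mathfrak t$ and root spaces $\g_\lambda=WX_\lambda$. The long simple root is $\alpha$. Put $\g_m=\g/p^m$, so that $\gb=\g_1$.
\item We identify $\gb$ with $\Sym^2V$, letting $vw$ act by $x\mapsto\omega(v,x)w+\omega(w,x)v$. The \emph{long root vectors} are the nonzero elements $sv^2$ with $s\in k$. They are the conjugates of the nonzero multiples of $X_\alpha$, and they span $\gb$ over $\F_p$. Let $\mathcal X$ be the set of nonzero $vw$ with $\omega(v,w)=0$. Its elements are nilpotent.
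\item Fix a generator of $\Z_p(1)$. The pairing $\langle X,Y\rangle=\operatorname{Tr}_{W/\Z_p}\tr(XY)$ identifies the Cartier dual of $\g_m$ with $\g_m(1)$. Reduction $\g_m\to\g_i$ is dual to multiplication by $p^{m-i}$. A lift of $\rb$ modulo $p^2$ gives connecting maps for $0\to\gb(i)\to\g_2(i)\to\gb(i)\to0$, which we denote by $\beta$.
\item $\Gamma_T$ is the Galois group of the maximal extension of $F$ unramified outside $T$ and infinity, and $\Gamma_v\supset I_v$ are decomposition and inertia groups. For $w\nmid p$ of norm $q_w$, let $\sigma_w$ be a Frobenius element and $\tau_w$ the generator of pro-$p$ tame inertia given by our generator of $\Z_p(1)$. Thus $\sigma_w\tau_w\sigma_w^{-1}=\tau_w^{q_w}$.
\item For cocycles $z,c$ of $\Gamma_w$ with values in unramified dual modules, $\inv_w(z\cup c)=\langle z(\tau_w),c(\sigma_w)\rangle$ if $c$ is unramified. This fixes the sign of $\inv$. If $z$ is unramified, the value is $\pm\langle z(\sigma_w),c(\tau_w)\rangle$. Signs written $\pm$ in such formulas do not depend on the prime.
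\item $K_0=F(\rb,\mu_p)$, and $K_\infty$ is the abelian extension of $K_0$ cut out by $\chi$ and $\kappa$. Let $K$ be the largest subextension of $K_\infty/K_0$ of exponent dividing $p$, and put $H=\Gal(K/F)$. A class in $H^1(\Gamma,\gb(1))$ that vanishes on $\Gamma_{K_\infty}$ comes from $H$.
\item A lift $\rho_m$ modulo $p^m$, with $m\geq2$, is \emph{full} if $\rho_m(\Gamma_{K_\infty})=\K_1/\K_m$. It suffices to check this modulo $p^2$. We write $K_\infty(\rho_m)$ for the extension of $K_\infty$ cut out by $\rho_m$.
\end{itemize}

\section{The Lifting Strategy}\label{strategy}

Let $T\supset S$ be finite, let $M$ be a finite $p$-primary $\Gamma_T$-module with Cartier dual $M^*$, and let $\Sigma\subset T$. Write $H^i_\Sigma(\Gamma_T,M)$ for the cohomology of the shifted mapping cone
\[C^\bullet(\Gamma_T,M)\oplus\bigoplus_{v\in\Sigma}C^{\bullet-1}(\Gamma_v,M)\]
of restriction. Cup product gives pairings
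\begin{equation}\label{pairing}
H^2_\Sigma(\Gamma_T,M)\times H^1_{T\setminus\Sigma}(\Gamma_T,M^*)\to\Q_p/\Z_p,
\end{equation}
functorial in $M$ and compatible with changes of $\Sigma$. For $\Sigma=T$ the pairing is perfect by Poitou--Tate duality \cite[Chapters 5 and 6]{Nek}. Infinite places play no role, as $p$ is odd.

Let $\rho_m:\Gamma_T\to G(W_m)$ lift $\rb$, and let $1\leq i\leq m$. Suppose given lifts $\rho_v$ of $\rho_m|_{\Gamma_v}$ modulo $p^{m+i}$ for $v\in T$. Choose a continuous set-theoretic lift $s:\Gamma_T\to G(W_{m+i})$ of $\rho_m$ with similitude $\kappa$. The cochains
\begin{equation}\label{cochains}
s(\gamma)s(\gamma')s(\gamma\gamma')^{-1},\qquad \rho_v(\gamma)s(\gamma)^{-1}\quad(v\in T)
\end{equation}
take values in $\K_m/\K_{m+i}=\g_i$ and define a class in $H^2_T(\Gamma_T,\g_i)$. We regard it as a functional $o_i$ on $H^1(\Gamma_T,\g_i(1))$, and write $o=o_1$. The functional in Theorem \ref{main} is the case $m=1$, $T=S$. With a suitable choice of sign, the following properties are standard.
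\begin{enumerate}
\item[(O1)] $o_i=0$ if and only if $\rho_m$ has a lift $\Gamma_T\to G(W_{m+i})$ that is $\K_m$-conjugate to $\rho_v$ at each $v\in T$.
\item[(O2)] Replacing $\rho_v$ by $(1+p^mz)\rho_v$, with $z\in Z^1(\Gamma_v,\g_i)$, adds $\inv_v(z\cup c)$ to $o_i(c)$.
\item[(O3)] Enlarging $T$, with unramified lifts at the new primes, does not change $o_i$ on the old classes.
\end{enumerate}

\begin{Lemma}\label{bockstein}
If $m\geq2$ and all the $\rho_v$ lift to $W$, then $o$ vanishes on $\beta H^0(\Gamma,\gb(1))$.
\end{Lemma}
\begin{proof}
The functional $o_2$ is defined, and $o$ is its composite with $H^1(\Gamma_T,\gb(1))\to H^1(\Gamma_T,\g_2(1))$. This map kills the image of $\beta$.
\end{proof}

\begin{Lemma}\label{ramify}
Let $Q$ be a finite set of primes outside $T$. For $w\in Q$ let $\rho_w$ be a lift of $\rho_m|_{\Gamma_w}$ modulo $p^{m+1}$ with $\rho_w(\tau_w)=1+p^mX_w$. Suppose that
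\[o(c)+\sum_{w\in Q}\langle X_w,c(\sigma_w)\rangle=0\qquad\text{for all }c\in H^1(\Gamma_T,\gb(1)).\]
Then $\rho_m$ has a lift $\rho^0:\Gamma_{T\cup Q}\to G(W_{m+1})$ with the following property. After conjugating the local lifts by elements of $\K_m$, we have $\rho_v=\rho^0|_{\Gamma_v}$ for $v\in T$, and $\rho_w=(1+p^my_w)\rho^0|_{\Gamma_w}$ for $w\in Q$, where $y_w$ is an unramified cocycle.
\end{Lemma}
\begin{proof}
By (O2) and (O3), the obstruction for $T\cup Q$ vanishes on $H^1(\Gamma_T,\gb(1))$. This subgroup is the common kernel of the pairings with unramified local classes at $Q$. So twisting by such classes kills the obstruction, and (O1) applies.
\end{proof}

The substance of Theorem \ref{main} is the implication $(3)\Rightarrow(1)$, which we prove in three steps.
\begin{enumerate}
\item In Section \ref{modp2} we construct a full lift modulo $p^2$ that lifts locally everywhere and has a large stock of ramified primes.
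\item In Section \ref{higher} we use that stock to cancel all later obstructions. This gives a lift to $W$, possibly with infinite ramification.
\item In Section \ref{selmer} we reduce this lift modulo a high power of $p$ and lift it again with finite ramification.
\end{enumerate}

\section{Preliminaries}

The $k$-Lie algebra $\gb$ is simple, with Killing form $(2n+2)\tr(XY)$. Its Killing form over $\F_p$ is therefore nondegenerate too. Hence every $\F_p$-linear derivation of $\gb$ is inner, and orthogonal projection gives a $G(k)$-equivariant left inverse to $\ad:\gb\to\End_{\F_p}(\gb)$. In particular,
\begin{equation}\label{split}
\ad:H^1(\Gamma,\gb(i))\to H^1(\Gamma,\End_{\F_p}(\gb)(i))\quad\text{is injective.}
\end{equation}

\begin{Lemma}\label{quadratic}
Let $L$ be a $k$-vector space of finite dimension at least $2$. Let $D:\Sym^2L\to\Sym^2L$ be additive, with $D(sv^2)\in vL$ for all $s\in k$ and $v\in L$. Then there is $A\in\End_k(L)$ such that $D(vw)=(Av)w+v(Aw)$.
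\end{Lemma}
\begin{proof}
Write $D=\sum D_\phi$, where $\phi$ runs over $\Gal(k/\F_p)$ and $D_\phi$ is $\phi$-semilinear. By independence of the characters $s\mapsto\phi(s)$, each $D_\phi$ satisfies the hypothesis. Choose coordinates and view $\Sym^2L$ as the quadratic forms in $\xi\in L^*$. Then $D_\phi(v^2)(\xi)=P(\phi v,\xi)$ for a polynomial $P$ of bidegree $(2,2)$, and
\[P(\phi v,Jv)=0\quad\text{for all $v\in L$ and all alternating matrices $J$ over $k$.}\]
As $p\geq5$, the left side has degree less than $|k|$ in each variable, so it vanishes as a polynomial.

If $\phi(s)=s^{p^r}$ is not the identity, the exponents $i+p^ri'$ with $0\leq i,i'\leq2$ are distinct. Then $P(v',Jv)=0$ for independent variables $v,v'$, and so $P=0$. If $\phi$ is the identity, $P$ vanishes on the irreducible quadric $\xi(v)=0$. Hence $P=2\xi(v)\xi(Av)$ for some $A$.
\end{proof}

\begin{Lemma}\label{inner}
Let $D:\gb\to\gb(1)$ be additive and $\Gamma$-equivariant. Suppose that $\langle D(X),Y\rangle=0$ whenever $X\in\mathcal X$ and $[X,Y]=0$. Then $D(X)=[X,\xi]$ for some $\xi\in H^0(\Gamma,\gb(1))$.
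\end{Lemma}
\begin{proof}
The hypothesis says that $D(X)\in[\gb,X]$ for $X\in\mathcal X$. So Lemma \ref{quadratic} applies and gives $A\in\End(V)$. Let $v,w$ be independent with $\omega(v,w)=0$. Then $(Av)w+v(Aw)=(Yv)w+v(Yw)$ for some $Y\in\gb$. Hence $Av-Yv=sv$ and $Aw-Yw=-sw$ for some $s\in k$, and
\[\omega(Av,w)+\omega(v,Aw)=0.\]
An alternating form that vanishes wherever $\omega$ does is a multiple of $\omega$. Thus $A\in\gb+k$, and $D(X)=[X,\xi]+s'X$ for unique $\xi\in\gb$ and $s'\in k$. Equivariance makes $\xi$ invariant in $\gb(1)$. It also gives $s'=0$, because $\bar\chi\neq1$.
\end{proof}

\begin{Lemma}\label{inflated}
Let $\rho_m$ be full, with $m\geq3$, and let $i\in\{0,1\}$. If $c\in H^1(\Gamma,\g_2(i))$ vanishes on $\Gamma_{K_\infty(\rho_m)}$, then its reduction $\bar c$ lies in $\beta H^0(\Gamma,\gb(i))$.
\end{Lemma}
\begin{proof}
View $c$ as a cocycle of $\Gal(K_\infty(\rho_m)/F)$, which has $\K_1/\K_m$ as a normal subgroup. There $\bar c(\exp pX)=D(X)$ for an additive equivariant map $D:\gb\to\gb(i)$. For $g=\exp pX$ and $g'=\exp pY$, the cocycle identity gives
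\[c(g^p)=pD(X),\qquad c(gg'g^{-1}g'^{-1})=p\bigl([X,DY]-[Y,DX]\bigr).\]
The commutator is $\exp(p^2[X,Y])$ modulo $\K_3$, so $D$ is a derivation. Hence $D(X)=[X,\xi]$, and $\xi$ is invariant. The cocycle $\beta\xi$ also restricts to $D$. It is the reduction of $\gamma\mapsto(\gamma\tilde\xi-\tilde\xi)/p$, where $\tilde\xi\in\g_3(i)$ lifts $\xi$. Subtracting this cocycle from $c$, we may assume that $D=0$.

Now $c(\exp pX)=pE(X)$ with $E\in\End_{\F_p}(\gb)$. The identity
\[c(\gamma g\gamma^{-1})=\gamma c(g)+(1-\gamma g\gamma^{-1})c(\gamma)\]
becomes $\ad\bar c(\gamma)=E-\gamma\cdot E$ in $\End_{\F_p}(\gb)(i)$. By \eqref{split}, $\bar c$ is a coboundary.
\end{proof}

\begin{Lemma}\label{nilclasses}
If $U(k)\subset\rb(\Gamma)\subset B(k)$, every class in $\Hn$ comes from $H^1(\Gal(K_0/F),ke_1^2(1))$.
\end{Lemma}
\begin{proof}
The group $U(k)$ is a Sylow $p$-subgroup of $\Gal(K_0/F)$. So it suffices to show that the restriction of $c\in\Hn$ to $U(k)$ has a representative with values in $ke_1^2$. For $u\in U(k)$, the value $c(u)$ is orthogonal to $kw^2$ for every $w\in V^u$. Hence every representative satisfies
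\begin{equation}\label{divisible}
c(u)\in\bigl((u-1)V\bigr)\cdot V.
\end{equation}
We also use the fact that if $c(z)=0$ and $u$ commutes with $z$, then $z$ fixes $c(u)$.

Let $z_i=1+e_i^2$. Suppose that $c(z_1)=\dots=c(z_{i-1})=0$. Then $c(z_i)$ lies in $\Sym^2(L_{i-1}^\perp)$, the space fixed by $z_1,\dots,z_{i-1}$. By \eqref{divisible} it lies in $e_iL_{i-1}^\perp=(z_i-1)\Sym^2(L_{i-1}^\perp)$. Subtracting coboundaries, we may thus assume that $c(z_i)=0$ for all $i$. On the abelian normal subgroup $1+\Sym^2L_n$, the cocycle is then an additive map to $\Sym^2L_n$. If $n=1$ we are done. Otherwise Lemma \ref{quadratic} applies to this map, and $Ae_i=0$ for all $i$. So the map is zero.

Let $U_j$ be the upper unitriangular group of $L_j$, viewed both as a quotient and as a subgroup of $U(k)$. We have shown, for $j=n$, that $c$ factors through $U_j$ and takes values in $\Sym^2L_j$. Assume this for some $j\geq2$. For $v\in L_{j-1}$ let $u_v\in U_j$ fix $L_{j-1}$ and send $e_j$ to $e_j+v$. By \eqref{divisible}, $c(u_v)\in vL_j$. Since $e_1L_j=(u_{e_1}-1)\Sym^2L_j$, we may assume that $c(u_{e_1})=0$. The element $u_{e_1}$ is central in $U_j$, so $c$ now takes values in $\Sym^2L_{j-1}$.

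If $j=2$ we are done. Otherwise, $v\mapsto c(u_v)$ is additive and kills $e_1$. For $v\notin ke_1$, the quadratic form $c(u_v)$ is then divisible by $v$, $v+e_1$ and $v+2e_1$, so it is zero. Such $v$ generate $L_{j-1}$. Hence $c$ factors through $U_{j-1}$, and we conclude by descending induction.
\end{proof}

\section{Local Conditions and Auxiliary Primes}

We begin with lifts away from $p$. The construction is that of Booher's minimally ramified lifts \cite{Boo}. We need it over $W$ itself, and with control of one matrix entry.

\begin{Lemma}\label{tame}
Let $\Delta$ be a subgroup of the diagonal torus of $G(k)$, identified with its Teichm\"uller lift. Let $\bar\Phi\in G(k)$ and a nilpotent $\bar N\in\gb$ commute with $\Delta$ and satisfy $\Ad(\bar\Phi)\bar N=q\bar N$, where $q\in\Z_p^\times$. Let $\nu\in W^\times$ lift the similitude of $\bar\Phi$.
\begin{enumerate}
\item There are lifts $\Phi\in G(W)$ and $N\in\g$ commuting with $\Delta$, such that $\Phi$ has similitude $\nu$, $N$ is nilpotent and $\Ad(\Phi)N=qN$. The centralizer of $(\Delta,N)$ in $\g$ surjects onto that of $(\Delta,\bar N)$ in $\gb$.
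\item If $\bar Ne_1=0$ and $\bar\Phi e_1\in ke_1$, we can also arrange that $e_1$ lifts to a $\Delta$-eigenvector $\tilde e$ with $N\tilde e=0$ and $\omega(\Phi\tilde e,\tilde e)=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Apply the normal form for nilpotent elements \cite[Chapter IV, \S2]{SS} to the self-dual eigenspaces of $\Delta$, and Jordan form to the dual pairs of eigenspaces. This gives an orthogonal decomposition $V=\bigoplus_jM_j\otimes k[t]/t^j$ with $\bar N=t$. Here $\Delta$ acts on the $M_j$, which carry nondegenerate forms, alternating for odd $j$ and symmetric for even $j$. Lift these forms to $W$ compatibly with $\Delta$, and let $N=t$.

The commutant of $(\Delta,N)$ is a free $W$-algebra whose formation commutes with base change, and it is stable under taking adjoints. Its unitary group $C$ is the centralizer of $(\Delta,N)$ in $\Sp_{2n}$, and is smooth because $p$ is odd. Over an unramified extension containing $\sqrt q$ and $\sqrt\nu$, the conditions on $\Phi$ have a solution: multiply $M_j\otimes t^i$ by $\sqrt\nu\,(\sqrt q)^{2i+1-j}$. The scheme of solutions is therefore a $C$-torsor, and $\bar\Phi$ lifts by Hensel's lemma. This proves (1).

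On $\ker N$ the form $\omega$ factors through the projection to the lift of $M_1$, and $\Phi$ induces a similitude of this quotient. If $e_1$ projects to zero, choose $\tilde e\in\ker N$ with zero projection. Otherwise take any $\Delta$-eigenvector $\tilde e\in\ker N$ lifting $e_1$, and let $e'$ be its projection. The group $C$ acts on the $\Delta$-eigenspace containing $e'$ through its full general linear or symplectic group. So we can multiply $\Phi$ by an element of $C(W)\cap\K_1$ to obtain $\Phi e'\in We'$.
\end{proof}

\begin{Cor}\label{corner}
Suppose that $p>2n$, $v\nmid p$ and $\rb(\Gamma_v)\subset B(k)$. Then $\rb|_{\Gamma_v}$ has a lift $\rho_v$ to $W$ with $\omega(\rho_v(\gamma)e_1,e_1)\equiv0\pmod{p^2}$ for all $\gamma\in\Gamma_v$.
\end{Cor}
\begin{proof}
Twisting by a character congruent to $1$, we may assume that $\kappa$ is a Teichm\"uller lift. Write $\Gamma_v=I'\rtimes\langle\sigma_v,\tau_v\rangle$, where $I'\subset I_v$ has order prime to $p$. After conjugation by $U(k)$, the group $\Delta=\rb(I')$ is diagonal. It is normal in $\rb(\Gamma_v)$ and meets $U(k)$ trivially, so it is central in $\rb(\Gamma_v)$.

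Apply Lemma \ref{tame} to $\bar\Phi=\rb(\sigma_v)$ and $\bar N=\log\rb(\tau_v)$. Define $\rho_v$ by the Teichm\"uller lift on $I'$ and by $\sigma_v\mapsto\Phi$, $\tau_v\mapsto\exp N$. Up to multiplication by a character, $p^{-1}\omega(\rho_v(\gamma)\tilde e,\tilde e)\bmod p$ is a cocycle. It vanishes on $I_v$ and on $\sigma_v$, hence everywhere. Finally conjugate by $\K_1$ to make $\tilde e=e_1$.
\end{proof}

Put $b=2d+1$. Let $d_v=d$ if $v\nmid p$, and $d_v=d+n^2[F_v:\Q_p]$ if $v\mid p$.

\begin{Def}
Let $\rho_v$ be a lift of $\rb|_{\Gamma_v}$ to $W$. A \emph{balanced condition} at $\rho_v$ of \emph{depth} $m_v\geq b$ consists of
\begin{itemize}
\item a compact set $\C_v\ni\rho_v$ of lifts to $W$, all congruent modulo $p^b$, and
\item a free $W_b$-submodule $Z_v\subset Z^1(\Gamma_v,\g_b)$ of rank $d_v$ containing the coboundaries,
\end{itemize}
such that for all $m\geq m_v$, $\rho\in\C_v$ and $z\in Z_v$, some member of $\C_v$ is congruent to $(1+p^mz)\rho$ modulo $p^{m+b}$.
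\end{Def}

For smooth points of the generic fibre, the next lemma goes back to \cite[\S4]{FKP1}. Fixing the conjugacy class of the monodromy operator lets us treat singular points without enlarging $W$.

\begin{Lemma}\label{balanced}
Let $\rho_v$ be any lift to $W$, regular de Rham if $v\mid p$. Then there is a balanced condition at $\rho_v$. If $v\mid p$, its members can be taken de Rham with the weights of $\rho_v$, and ordinary if $\rho_v$ is.
\end{Lemma}
\begin{proof}
All lifts factor through a quotient of $\Gamma_v$ with finitely many topological generators $\gamma_1,\dots,\gamma_r$. Use the elements $\log(\rho(\gamma_i)\rho_v(\gamma_i)^{-1})$ as coordinates in $\g^r$, and put $E=W[1/p]$. It suffices to find an $E$-analytic submanifold of dimension $d_v$ through $\rho_v$ that consists of suitable lifts and is locally stable under conjugation. Indeed, let $Z$ be the intersection of its tangent space with $\g^r$. For large $m_v$, the manifold contains the graph of an analytic map $\phi$ from $p^{m_v}Z$ to a complement of $Z$, with $\phi(0)=0$ and $|\phi(y)-\phi(y')|\leq|p^b||y-y'|$. Take this graph for $\C_v$, and take $Z_v=Z/p^b$.

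Let $v\nmid p$, and let $C$ be the centralizer of $\rho_v(I_v)$ in $\Sp_{2n}(E)$. Keep $\rho_v|_{I_v}$ fixed and multiply $\rho_v(\sigma_v)$ by an element of $C$ near $1$. Then conjugate by $\exp Y$, with $Y$ small in a complement to the Lie algebra of $C$. This is an immersion of dimension $d$, and its image is the required manifold.

Let $v\mid p$, and let $\rho_v$ become semistable over a finite Galois extension $F'/F_v$. By \cite[Theorem 2.5.5]{Kis}, the lifts to finite $E$-algebras that are semistable over $F'$, with weights in a given interval, are represented by a quotient of the generic fibre of the lifting ring. Their $(\varphi,N)$-modules form a locally free family over it. Consider the locally closed subscheme on which the cokernels of all powers of $N$ are locally free of the same ranks as at $\rho_v$. We claim that it is smooth of dimension $d_v$ at $\rho_v$.

This can be checked after extending $E$. By \cite{CF}, an infinitesimal deformation is then the same as a deformation of the associated Weil--Deligne representation together with its Hodge filtration. The action of inertia has finite image, so it is rigid. A first-order change of $N$ that preserves the ranks of its powers lies in $[N,\mathfrak{gl}_{2n}]$. By projection and averaging, it is induced by an inertia-invariant element of $\mathfrak{sp}_{2n}$. So on our subscheme the pair formed by the inertial action and $N$ is constant up to conjugation. Let $C$ be its centralizer in $\Sp_{2n}$. What remains is to deform Frobenius in a coset of $C$, and the filtration in a product of flag varieties of dimension $n^2[F_v:\Q_p]$, modulo the action of $C$. This problem is unobstructed. The dimension of its tangent space exceeds that of its automorphism group by $n^2[F_v:\Q_p]$. Adding a framing proves the claim, and the $E$-points near $\rho_v$ form the required manifold.

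If $\rho_v$ is ordinary, its Newton and Hodge polygons coincide and have distinct slopes. Both polygons are constant near $\rho_v$. At nearby points the steps of the slope filtration are therefore weakly admissible. They give a stable full flag whose graded characters on $I_{F'}$ are those of $\rho_v$. Such a flag is unique. Hence it is self-dual and, by compactness, close to the flag of $\rho_v$. So the nearby lifts are ordinary.
\end{proof}

We turn to the auxiliary primes. Fix a $p$-th power $\gamma_0$ in $\Gamma_K$ with $q_0=\chi(\gamma_0)\neq1$, and put $e=\max_{0<i<2n}v_p(q_0^i-1)$. Let $\varrho^\vee$ be half the sum of the positive coroots. For $\gamma\in\Gamma_K$ satisfying
\begin{equation}\label{trivial}
\chi(\gamma)\equiv q_0\pmod{p^{e+1}},\qquad\kappa(\gamma)\equiv1\pmod{p^2},
\end{equation}
put $t_\gamma=\kappa(\gamma)^{1/2}\varrho^\vee(\chi(\gamma))$, taking square roots congruent to $1$. Then $t_\gamma\equiv1\pmod{p^2}$, $\alpha(t_\gamma)=\chi(\gamma)$, and $v_p(\lambda(t_\gamma)-1)\leq e$ for every root $\lambda$.

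\begin{Def}
A prime $w\notin S$ is \emph{trivial} if it splits completely in $K$ and $\sigma_w$ satisfies \eqref{trivial}. For such $w$ and $y\in pW$, let $\rho_{w,y}$ be the lift
\[\sigma_w\mapsto t_{\sigma_w},\qquad\tau_w\mapsto\exp(yX_\alpha).\]
Let $g\in\Sp_{2n}(W)$. An element $\gamma\in\Gamma_K$ has \emph{type $g$} for a lift $\rho_m$ if it satisfies \eqref{trivial} and $\rho_m(\gamma)=gt_\gamma g^{-1}$.
\end{Def}

Having type $g$ depends only on the image of $\gamma$ in a finite quotient of $\Gal(K_\infty(\rho_m)/K)$. If $\rho_m$ is full, every type is attained by a product of two $p$-th powers in $\Gamma_K$. Indeed, $gt_{\gamma_0}g^{-1}\rho_m(\gamma_0)^{-1}$ lies in $\K_2/\K_m$, so it equals $\rho_m(\delta^p)$ for some $\delta\in\Gamma_{K_\infty}$. Then $\delta^p\gamma_0$ has type $g$.

\begin{Lemma}\label{uniform}
If $w$ is trivial and $y\in p^{b+e}W$, there is a balanced condition at $\rho_{w,y}$ of depth $b+2e$, with
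\[Z_w=\Bigl\{z: z(\sigma_w)\in\Bigl(\ker(\alpha|_{\mathfrak t})\oplus\bigoplus_\lambda\g_\lambda\Bigr)\otimes W_b,\ \ z(\tau_w)\in W_bX_\alpha\Bigr\}.\]
\end{Lemma}
\begin{proof}
Let $\C_w$ consist of the $\K_b$-conjugates of the lifts $\sigma_w\mapsto t$, $\tau_w\mapsto\exp(y'X_\alpha)$. Here $y'\in p^{b+e}W$, and $t$ is diagonal with $\alpha(t)=q_w$ and $t\equiv t_{\sigma_w}\pmod{p^{b+e}}$. The module $Z_w$ is free of rank $d$ and contains the coboundaries.

Suppose that $z(\sigma_w)=Y_0+\sum Y_\lambda$ and $z(\tau_w)=sX_\alpha$, with all terms lifted to $W$ and $\alpha(Y_0)=0$. Replace $t$ by $\exp(p^mY_0)t$ and $y'$ by $y'+p^ms$. Then conjugate by
\[\exp\Bigl(p^m\sum_\lambda\frac{Y_\lambda}{1-\lambda(t)}\Bigr)\in\K_{m-e}.\]
For $m\geq b+2e$ this multiplies the lift by $1+p^mz$ modulo $p^{m+b}$. Conjugation by $\K_b$ does not alter that factor.
\end{proof}

The next lemma is a form of Neukirch's argument \cite{Neu}. Over $K$ we identify $\mu_p$ with $\F_p$.

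\begin{Lemma}\label{neukirch}
Let $L\supset K$ be finite Galois over $F$ and unramified outside $T\supset S$. For each prime $u$ of $K$ above $T$ let $a_u\in H^1(K_u,\F_p)$ be unramified, and zero above $S$. Let $\gamma\in\Gal(L/K)$. Suppose that
\[\theta(\gamma)=0\quad\text{and}\quad\sum_u\inv_u(a_u\cup\theta)=0\qquad\text{for all }\theta\in\Hom(\Gal(L/K),\F_p).\]
Then there is $\phi\in\Hom(\Gamma_K,\F_p)$ with local components $a_u$ that ramifies at exactly two primes. These have Frobenius $\gamma$ in $L/K$ and lie over distinct primes of $F$, outside $T$ and completely split in $K$. The character $\phi$ is locally trivial at all their other $H$-conjugates.
\end{Lemma}
\begin{proof}
Let $K'$ be the maximal elementary abelian $p$-extension of $K$ unramified outside $T$. By hypothesis, $\gamma$ extends to $\gamma'\in\Gal(LK'/K)$ with $\theta(\gamma')=-\frac12\sum_u\inv_u(a_u\cup\theta)$ for all characters $\theta$ of $\Gal(K'/K)$. Let $w$ be a prime of $K$ outside $T$, of degree one over $F$, with Frobenius $\gamma'$. Poitou--Tate duality gives a Kummer class $\pi_w\in K^\times/K^{\times p}$ with components $a_u/2$ above $T$, valuation $1$ at $w$, and no other ramification.

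For two such primes $w,w'$ and $g\in H$ with $gw'\neq w$, let $s_g(w,w')\in\mu_p$ be the power residue symbol of $\pi_w$ at $gw'$. The Hilbert symbols $(\pi_w,g\pi_{w'})$ are trivial above $T$, so the product formula gives
\begin{equation}\label{symmetry}
s_g(w,w')=g\bigl(s_{g^{-1}}(w',w)\bigr).
\end{equation}
Choose $w_1,w_2,\dots$ successively, over distinct primes of $F$, so that
\[s_g(w_i,w_j)=s_g(w_i,w_i)^{-1}\qquad(i<j,\ g\neq1).\]
These are Chebotarev conditions on $w_j$ in the fields $K((g^{-1}\pi_{w_i})^{1/p})$. Each of these fields ramifies at a prime where the others and $LK'$ do not, so the conditions can be met.

By the pigeonhole principle there are $i<j$ with $s_g(w_i,w_i)=s_g(w_j,w_j)$ for all $g\neq1$. Two applications of \eqref{symmetry} then give $s_g(w_j,w_i)=s_g(w_i,w_i)^{-1}$. So $\pi_{w_i}\pi_{w_j}$ is a $p$-th power at $gw_i$ and $gw_j$ for all $g\ne1$. Take $\phi$ to be its Kummer character.
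\end{proof}

Let $\rho_m:\Gamma_T\to G(W_m)$ be full. For a prime $u$ of $K$ above $T\setminus S$, define $x_u\in\gb(-1)$ by $\rho_m(\tau_u)\equiv1+px_u\pmod{p^2}$. Then $x_{gu}=gx_u$ for $g\in H$. Let $a=(a_u)$ be a family of elements of $\gb$ indexed by these primes. We view $a_u$ as the unramified homomorphism with Frobenius value $a_u$, and put
\[\Theta(a)=\sum_ux_u\otimes a_u\in\gb(-1)\otimes_{\F_p}\gb.\]
For a prime $w$ of $F$, we also write $w$ for the prime of $K$ determined by $\Gamma_w$.

\begin{Prop}\label{twist}
If $\Theta(a)=0$, there is $f\in\Hom(\Gamma_K,\gb)$ that is trivial above $S$, has components $a_u$ above $T\setminus S$, and has the following property. Let $w\notin T$ be a prime above which $f$ ramifies. Then $w$ is trivial and, for suitable choices of $\Gamma_w$, $\sigma_w$ and $g$:
\begin{itemize}
\item $\sigma_w$ has type $g$ for $\rho_m$;
\item $f(\sigma_w)=0$ and $f(\tau_w)\in k\Ad(g)X_\alpha$;
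\item $f$ is trivial at the other primes of $K$ above $w$.
\end{itemize}
In particular, $(1+p^{m-1}\cores f)\rho_m$ restricts at $w$ to the reduction of $g\rho_{w,y}g^{-1}$ for some $y\in p^{m-1}W$.
\end{Prop}
\begin{proof}
Choose an $\F_p$-basis of $\gb$ consisting of long root vectors $Y_i\in k\Ad(g_i)X_\alpha$, and write $a_u=\sum_ia_{u,i}Y_i$. Choose $L\subset K_\infty(\rho_m)$, finite Galois over $F$ and containing $K$, large enough to detect types. Let $\gamma_i$ be a product of $p$-th powers that has type $g_i$. By fullness, the restriction to $\Gamma_{K_\infty}$ of any $\theta\in\Hom(\Gal(L/K),\F_p)$ factors through a linear form $\theta_0$ on $\K_1/\K_2=\gb$. Hence
\[\sum_u\inv_u(a_{u,i}\cup\theta)=\pm\theta_0\Bigl(\sum_ua_{u,i}x_u\Bigr)=0.\]

We now apply Lemma \ref{neukirch} to $(a_{u,i})$ and $\gamma_i$ for $i=1,2,\dots$ in turn, obtaining characters $\phi_i$. After each step, add the two new primes of $F$ to $T$ and prescribe zero components above them. Also adjoin to $L$ the fields of all $H$-conjugates of $\phi_i$, and extend the later $\gamma_{i'}$ by the identity on these fields. Their ramification shows that they are linearly disjoint from $L$ over $K$. They are unramified at the old primes, so the hypotheses of the lemma persist. The sum $f=\sum\phi_iY_i$ has the required properties, once $\sigma_w$ is multiplied by a suitable power of $\tau_w$.
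\end{proof}

\section{Lifting Modulo $p^2$}\label{modp2}

In this section and the next we fix the local lifts of Theorem \ref{main} and assume condition (3).

\begin{Def}
A \emph{system of level $m\geq2$} consists of a finite set $T=S\sqcup Q_0\sqcup Q_1\sqcup P$, a lift $\rho_m:\Gamma_T\to G(W_m)$ of $\rb$, and lifts $\rho_v$ of $\rho_m|_{\Gamma_v}$ to $W$ for all $v\in T$, subject to these conditions.
\begin{itemize}
\item For $v\in S$, the lift $\rho_v$ is strictly equivalent to the given one.
\item The primes of $Q_0$ split completely in $K$ and are indexed by $\mathcal X$. If $w$ has index $X$, then $\rho_w(\tau_w)=\exp(pN)$, where $N$ lifts $X$ and the centralizer of $N$ in $\g$ surjects onto that of $X$ in $\gb$.
\item Each $w\in P$ is trivial, and $\rho_w$ is $\Sp_{2n}(W)$-conjugate to some $\rho_{w,y}$.
\end{itemize}
\end{Def}

The inertia groups at $Q_0$ lie in $\Gamma_{K_\infty}$, and $\mathcal X$ spans $\gb$. So $\rho_m$ is full.

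\begin{Prop}\label{leveltwo}
There is a system of level $2$.
\end{Prop}
\begin{proof}
The functionals $c\mapsto\langle X,c(\gamma)\rangle$ attached to nilpotent pairs have common kernel $\Hn$ in $H^1(\Gamma_S,\gb(1))$. So $-o$ is a finite sum of them. By Chebotarev, realize the pairs in this sum as $(\sigma_w,X_w)$, for $w$ in a set $Q_1$. Here Frobenius elements are prescribed in the finite extension of $K$ cut out by all classes in $H^1(\Gamma_S,\gb(1))$. For each $X\in\mathcal X$ choose a further prime $w$ that splits completely in this extension, and put $X_w=X$. These primes form $Q_0$. Let $Q=Q_0\cup Q_1$.

For $w\in Q$, Lemma \ref{tame} with $\Delta=1$ gives a lift $\rho_w$ with $\rho_w(\sigma_w)=\Phi_w$ and $\rho_w(\tau_w)=\exp(pN_w)$, where $N_w$ lifts $X_w$. Lemma \ref{ramify} now gives a full lift $\rho^0$ modulo $p^2$. It agrees with the local lifts at $S$, and differs from them at $w\in Q$ by unramified cocycles, with Frobenius values $y_w$. For this lift $x_w=X_w$.

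We first arrange that
\begin{equation}\label{coinvariants}
\sum_{w\in Q}x_w\otimes y_w=0\quad\text{in the coinvariants }(\gb(-1)\otimes_{\F_p}\gb)_H.
\end{equation}
Consider the class in $H^2(\Gamma,\gb)$ that obstructs lifting $\rho^0$ modulo $p^3$. It is locally trivial outside $Q$. At $w\in Q$, substitute $\exp(-py_w)\Phi_w$ and $\exp(pN_w)$ into the tame relation. This shows that its image in $H^2(\Gamma_w,\gb)=\gb(-1)/(\sigma_w-1)$ is $\pm[x_w,y_w]$. Global reciprocity gives
\begin{equation}\label{reciprocity}
\sum_{w\in Q}\langle\xi,[x_w,y_w]\rangle=0\qquad\text{for all }\xi\in H^0(\Gamma,\gb(1)).
\end{equation}
For $w\in Q_0$ we may add to $y_w$ any $Y$ commuting with $X_w$. To do so, multiply $\Phi_w$ by $\exp(p\tilde Y)$, where $\tilde Y$ lifts $Y$ and commutes with $N_w$. The linear forms on the coinvariants are the maps $x\otimes y\mapsto\langle D(x),y\rangle$ with $D\in\Hom_\Gamma(\gb,\gb(1))$. If such a form kills all the possible changes $x_w\otimes Y$, then $D=[\,\cdot\,,\xi]$ by Lemma \ref{inner}. By \eqref{reciprocity} it then kills $\sum x_w\otimes y_w$. So suitable changes achieve \eqref{coinvariants}.

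Let $a$ be the family with $a_w=y_w$ for $w\in Q$ and zero at the other primes above $Q$. Its local corestriction at $w$ is the class of $y_w$, because corestriction for a procyclic group is the projection $\gb\to\gb/(\sigma_w-1)$. The map $\Theta$ is $H$-equivariant, and it is surjective since $\mathcal X$ spans $\gb$. By \eqref{coinvariants} we can therefore make $\Theta(a)=0$ by adding families of the form $(g-1)a'$, with $g\in H$. This does not change the local corestrictions.

Take $f$ as in Proposition \ref{twist} and put $\rho_2=(1+p\cores f)\rho^0$. After conjugating the local lifts by $\K_1$, we obtain a system in which $P$ is the set of newly ramified primes.
\end{proof}

\section{Lifting Modulo Higher Powers of $p$}\label{higher}

A \emph{modification} of a system of level $m$ is a system of level at least $m$, with the same $Q_0$ and $Q_1$ and a possibly larger $P$, such that:
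\begin{itemize}
\item the global lift and the old local lifts are unchanged modulo $p^{m-1}$;
\item the lifts at the old primes of $P$ are changed only by conjugation;
\item the parameters $y$ at the new primes of $P$ lie in $p^{m-1}W$.
\end{itemize}

\begin{Lemma}\label{variation}
Every system of level $m\geq2$ has a modification of level $m$ whose obstruction $o$ vanishes on $H^1(H,\gb(1))$.
\end{Lemma}
\begin{proof}
Consider families $a$ supported above $Q_0$ and satisfying
\begin{equation}\label{constraints}
\Theta(a)=0,\qquad\sum_{g\in H}g^{-1}a_{gw}=0\quad(w\in Q_0).
\end{equation}
Take $f$ as in Proposition \ref{twist}, let $h$ be a cocycle representing $\cores f$, and put $\rho_m^+=(1+p^{m-1}h)\rho_m$. Let $T'$ be the union of $T$ with the new primes, and let $\Sigma=S\cup Q_1$.

The cocycle $h$ vanishes on $\Gamma_w$ for $w\in Q_0\cup P$, and there we keep $\rho_w$. For $v\in\Sigma$, the local triviality of $f$ lets us lift it to a class with supports as in \eqref{pairing}. Corestriction then gives $h|_{\Gamma_v}=dr_v$ with $r_v\in\gb$. Choose lifts $\tilde r_v\in\g$, and conjugate $\rho_v$ by $\exp(-p^{m-1}\tilde r_v)$. At the new primes use the lifts of Proposition \ref{twist}. This is a modification. We claim that its obstruction $o^+$ satisfies
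\begin{equation}\label{change}
o^+(c)-o(c)=\pm\sum_{w\in Q_0}\sum_{g\in H}\langle c(g),[x_{gw},a_{gw}]\rangle
\end{equation}
for every $c\in Z^1(H,\gb(1))$.

\emph{The change is a Bockstein class.} The primes of $T'\setminus\Sigma$ split completely in $K$, so $c$ vanishes identically on their decomposition groups. It thus defines a class in $H^1_{T'\setminus\Sigma}(\Gamma_{T'},\gb(1))$. By \eqref{pairing} and (O3), we need only compare the two obstruction classes in $H^2_\Sigma(\Gamma_{T'},\gb)$.

Put $\epsilon=p^{m-1}/2$ and consider the midpoint $\rho_m'=(1+\epsilon h)\rho_m$. It has the local lifts $\rho_v'=\exp(-\epsilon\tilde r_v)\rho_v\exp(\epsilon\tilde r_v)$ at $v\in\Sigma$. Let $s$ be a set-theoretic lift of $\rho'_m$ modulo $p^{m+1}$, and let $\tilde h$ be a $\g_2$-valued cochain lifting $h$. The new and old obstructions are given by \eqref{cochains} for
\[s^\pm=\exp(\pm\epsilon\tilde h)s,\qquad\rho_v^\pm=\exp(\mp\epsilon\tilde r_v)\rho'_v\exp(\pm\epsilon\tilde r_v),\]
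with the upper and lower signs respectively. The group $\K_{m-1}/\K_{m+1}$ has class at most two. In the Campbell--Hausdorff expansions of \eqref{cochains}, the constant and quadratic terms in $\epsilon$ are the same for both signs. The difference of the logarithms is therefore
\[p^{m-1}\bigl(d\tilde h,\ (d\tilde r_v-\tilde h|_{\Gamma_v})_{v\in\Sigma}\bigr),\]
where $\Gamma$ acts on $\g_2$ through $\rho'_m$. So, up to sign, the obstruction classes differ by $\beta'(h,(r_v))$, where $\beta'$ is the connecting map for $\rho'_m\bmod p^2$.

\emph{The pairing with $c$ is a sum of local terms.} Under Shapiro's lemma, corestriction and restriction are induced by the sum map $\Z[H]\otimes M\to M$ and its dual, the diagonal map. They commute with $\beta'$. So we must pair $\beta'f$ with the image of $c$ in $H^1_{T'\setminus\Sigma}(\Gamma_{T'},\Z[H]\otimes\gb(1))$. As a global cocycle, that image is the coboundary of $-\sum_gg\otimes c(g)$. Its class therefore comes from the local invariants $\pm\sum_gg\otimes c(g)$ at the primes of $T'\setminus\Sigma$. Hence
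\[o^+(c)-o(c)=\pm\sum_{w\in T'\setminus\Sigma}\ \sum_{g\in H}\inv_{gw}\bigl(\beta'f\cup c(g)\bigr).\]

Where $f$ is locally trivial, the term is zero. At a new ramified prime, $\sigma_w$ acts trivially on $\g_2$, $q_w\equiv1\pmod{p^2}$, and $\tau_w$ fixes every lift of $f(\tau_w)$ to $\g_2$. So $f$ lifts locally to $\g_2$, and the term is again zero. At a prime $u$ above $Q_0$, the homomorphism $f$ is unramified, and the tame relation gives $(\beta'f)_u=\pm[x_u,a_u]$. This proves \eqref{change}.

\emph{Every change occurs.} The right side of \eqref{change} is linear in $a$. It remains to show that if it vanishes for all $a$ satisfying \eqref{constraints}, then $c$ is a coboundary. In that case it is a linear combination of the constraints. So there are $b_w\in\gb$ and $E\in\Hom_{\F_p}(\gb(-1),\gb)$ with
\[[c(g),x_{gw}]=gb_w+E(x_{gw})\qquad(g\in H,\ w\in Q_0).\]
Taking $g=1$ gives $b_w=-E(x_w)$. Since the $x_w$ span $\gb(-1)$, we get $\ad c(g)=E-g\cdot E$. By \eqref{split}, $c$ is a coboundary.
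\end{proof}

\begin{Prop}\label{step}
Every system of level $m\geq2$ has a modification of level $m+1$.
\end{Prop}
\begin{proof}
By Lemmas \ref{variation} and \ref{bockstein}, we may assume that $o$ vanishes on
\[A_0=H^1(H,\gb(1))+\beta H^0(\Gamma,\gb(1)).\]
Put $L=K_\infty(\rho_m)$ and $A=H^1(\Gal(L/F),\gb(1))$. A class $c\in A$ restricts on $\Gamma_{K_\infty}$ to an equivariant map $D:\K_1/\K_2=\gb\to\gb(1)$. Let $w\in Q_0$ have index $X$, and let $Y$ commute with $X$. We may multiply $\rho_w(\sigma_w)$ by $\exp(p^m\tilde Y)$, where $\tilde Y$ lifts $Y$ and commutes with $\rho_w(\tau_w)$. By (O2) this changes $o(c)$ by $\pm\langle Y,D(X)\rangle$. If all these changes vanish at $c$, Lemma \ref{inner} shows that some $c-\beta\xi$ vanishes on $\Gamma_{K_\infty}$, so $c\in A_0$. Thus we can arrange that $o$ vanishes on $A$.

It follows that $-o$ is a sum of functionals $c\mapsto\langle X,c(\delta)\rangle$ on $H^1(\Gamma_T,\gb(1))$, with $\delta\in\Gamma_L$ and $X\in k\Ad(g)X_\alpha$ a long root vector. If $\gamma$ has type $g$, then so does $\delta\gamma$, and
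\[\langle X,c(\delta)\rangle=\langle X,c(\delta\gamma)\rangle+\langle-X,c(\gamma)\rangle.\]
By Chebotarev, realize the terms on the right by new trivial primes $w$. Give them local lifts $g\rho_{w,y}g^{-1}$, with $y\in p^mW$ chosen so that $X_w=X$ or $-X$ respectively. Lemma \ref{ramify} yields a lift $\rho^0$ modulo $p^{m+1}$ that has the desired restrictions, except for unramified errors $y_w$ at the new primes.

Let $a$ be the family with $a_w=y_w$ at these primes and zero elsewhere. Since $m\geq2$, we have $x_w=0$ there, so $\Theta(a)=0$. Apply Proposition \ref{twist} to $\rho^0$, and put $\rho_{m+1}=(1+p^m\cores f)\rho^0$. After conjugating the local lifts by $\K_m$, this is the required system.
\end{proof}

Iterating and passing to the limit gives the following.

\begin{Cor}\label{infinite}
There is a lift $\rho_\infty:\Gamma\to G(W)$ of $\rb$ that is full modulo $p^2$ and strictly equivalent to the given lift at each $v\in S$. At all but finitely many of its ramified primes, $w$ is trivial and $\rho_\infty|_{\Gamma_w}$ is $\Sp_{2n}(W)$-conjugate to some $\rho_{w,y}$ with $y\in p^{b+e}W$.
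\end{Cor}

\section{Annihilating the Relative Dual Selmer Group}\label{selmer}

Choose a balanced condition at $\rho_\infty|_{\Gamma_v}$ for each $v$ that lies in $S$ or ramifies in $\rho_\infty$. Use Lemma \ref{balanced} at $S$ and at the finitely many exceptions in Corollary \ref{infinite}, and Lemma \ref{uniform} elsewhere. The depths are then bounded. Given $j\geq2$, choose $N$ such that $N-b$ exceeds $j$ and all the depths. Put $\rho_N=\rho_\infty\bmod p^N$, and let $T$ be the union of $S$ with the finitely many primes ramified in $\rho_N$.

For $i\leq b$, let $\mathcal N_{v,i}$ be the image of $Z_v$ in $H^1(\Gamma_v,\g_i)$. These conditions and their annihilators define Selmer groups
\[\Sel_i\subset H^1(\Gamma_T,\g_i),\qquad\Sel_i^*\subset H^1(\Gamma_T,\g_i(1)).\]
Let $R$ and $R^*$ be the images of $\Sel_b\to\Sel_1$ and $\Sel_b^*\to\Sel_1^*$. Put $R_0=\beta H^0(\Gamma,\gb)$ and $R_0^*=\beta H^0(\Gamma,\gb(1))$. The group we shall annihilate is $R^*/R_0^*$.

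\begin{Lemma}\label{count}
We have $R_0^*\subset R^*$. If $R^*\neq R_0^*$, then $R\not\subset R_0$.
\end{Lemma}
\begin{proof}
By the definition of a balanced condition, applied with $m$ large, every element of $Z_v$ lifts to a cocycle with values in $\g_{b+1}$. So the image of the connecting map $H^0(\Gamma,\gb(1))\to H^1(\Gamma_T,\g_b(1))$ is orthogonal to each $\mathcal N_{v,b}$. Its reduction modulo $p$ is $R_0^*$, which proves the inclusion.

By fullness, the $\Gamma$-invariants of $\g_i$ and $\g_i(1)$ are killed by $p$. So their lengths $h^0$ and $h^{0*}$ do not depend on $i$, and they equal $\dim_kR_0$ and $\dim_kR_0^*$. Next,
\[\len\mathcal N_{v,i}-\len H^0(\Gamma_v,\g_i)=i(d_v-d).\]
Since $\rb$ is odd, the invariants of $\g_i$ at each real place have length $in^2$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} therefore gives
\begin{equation}\label{wiles}
\len\Sel_i-\len\Sel_i^*=h^0-h^{0*}.
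\end{equation}
As $Z_v$ is free and contains the coboundaries, $\mathcal N_{v,i}$ is both the image of $\mathcal N_{v,b}$ under reduction and its preimage under multiplication by $p^{b-i}$. Hence
\[0\to H^0(\Gamma,\gb)\to\Sel_{b-1}\to\Sel_b\to R\to0\]
is exact, and so is the analogous sequence for the dual groups. With \eqref{wiles} this gives $\dim R-\dim R^*=h^0-h^{0*}$. So $\dim R^*>\dim R_0^*$ forces $\dim R>\dim R_0$.
\end{proof}

\begin{Prop}\label{kill}
After adding finitely many trivial primes $w$ to $T$, with $\rho_N|_{\Gamma_w}\equiv\rho_{w,0}$ and with the conditions of Lemma \ref{uniform}, we have $R^*=R_0^*$.
\end{Prop}
\begin{proof}
Lemma \ref{count} remains valid after such additions. Suppose that $R^*\neq R_0^*$. We shall add one prime that lowers the length of $\Sel_b$, which suffices.

Choose $f\in\Sel_b$ and $\psi\in\Sel_b^*$ whose reductions lie outside $R_0$ and $R_0^*$. Put $L=K_\infty(\rho_N)$. By Lemma \ref{inflated}, the homomorphisms $f|_{\Gamma_L}$ and $\psi|_{\Gamma_L}$ are nonzero modulo $p^2$. For $Y\in\g_b$, let $\phi(Y)$ be the value of $\alpha$ on the $\mathfrak t$-component of $Y$, and let $\phi^*(Y)=\tr(X_\alpha Y)$.

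The group $f(\Gamma_L)$ is stable under $\K_1$. If it contains $p^iY$, then for each $X\in\g$ it contains an element congruent to $p^{i+1}[X,Y]$ modulo $p^{i+2}$. Since $\gb$ is simple, it is spanned over $k$ by the elements obtained from any nonzero element by fewer than $d$ brackets. Thus $\phi\circ f$ is nonzero modulo $p^{d+1}$ on $\Gamma_L$. The same holds for $\phi^*\circ\psi$.

Let $\gamma$ have type $1$. The $\delta\in\Gamma_L$ with $\phi(f(\delta\gamma))\equiv0\pmod{p^{d+1}}$ lie in one coset of a subgroup of index at least $p$, and likewise for $\psi$. Two such cosets cannot cover $\Gamma_L$. By Chebotarev there is a trivial prime $w\notin T$, with $\sigma_w$ of type $1$, such that $\phi(f(\sigma_w))$ and $\phi^*(\psi(\sigma_w))$ both have valuation at most $d$.

Let $\Sel_b'$ be the Selmer group for $T\cup\{w\}$. Its subgroup of classes unramified at $w$ is the kernel of $z\mapsto\phi(z(\sigma_w))$ on $\Sel_b$, which has colength at least $b-d$ in $\Sel_b$. If $z\in\Sel'_b$ and $z(\tau_w)=yX_\alpha$, then reciprocity applied to $z$ and the multiples of $\psi$ gives $y\,\phi^*(\psi(\sigma_w))=0$. So $y$ lies in a module of length at most $d$. Therefore
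\[\len\Sel_b'\leq\len\Sel_b-(b-d)+d<\len\Sel_b.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $(1)\Rightarrow(2)$ is clear.

Assume (2), and call the lift $\rho_2$. Let $w\notin S$ be ramified in $\rho_2$. In a lift of $\rho_2|_{\Gamma_w}$ to $W$, the eigenvalues of $\tau_w$ are roots of unity congruent to $1$ modulo $p$, so they equal $1$. Hence $\rho_2(\tau_w)=1+pX_w$, where $(\sigma_w,X_w)$ is a nilpotent pair. By (O1)--(O3), we have $o(c)=-\sum_w\langle X_w,c(\sigma_w)\rangle$. This gives (3).

Assume (3), and take $T$ as in Proposition \ref{kill}. Let $r\geq N$. Suppose that $\rho_r:\Gamma_T\to G(W_r)$ is congruent to $\rho_N$ modulo $p^{N-b+1}$, and that at each $v\in T$ it is the reduction of a member of $\C_v$. Let $o$ be the resulting obstruction to lifting $\rho_r$ modulo $p^{r+1}$. Put $m=r+1-b$, and let $o_b$ be the obstruction to lifting $\rho_r\bmod p^m$ modulo $p^{r+1}$, with the same local lifts. Using one set-theoretic lift in \eqref{cochains} for both, we see that $o_b(c)=o(c\bmod p)$.

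Since $R^*=R_0^*$, Lemma \ref{bockstein} shows that $o_b$ vanishes on $\Sel^*_b$. So there are $z_v\in Z_v$ with $o_b(c)+\sum_v\inv_v(z_v\cup c)=0$ for all $c$. Twist the local lifts by the $z_v$ within $\C_v$. By (O2) and (O1) we obtain $\rho_{r+1}:\Gamma_T\to G(W_{r+1})$, congruent to $\rho_r$ modulo $p^{r+1-b}$. As $Z_v$ contains the coboundaries, $\rho_{r+1}|_{\Gamma_v}$ is again the reduction of a member of $\C_v$.

The $\rho_r$ converge to a lift $\rho:\Gamma_T\to G(W)$, and $\rho|_{\Gamma_v}\in\C_v$ by compactness. This gives (c). Finally $\rho\equiv\rho_\infty\pmod{p^j}$, which gives (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{borel}]
Only $(2)\Rightarrow(1)$ needs proof. The bound on $p$ implies that $p\nmid6(n+1)$. Take $B(W)$-valued ordinary lifts at $v\mid p$, and the lifts of Corollary \ref{corner} at the other $v\in S$. We check condition (3) of Theorem \ref{main}, and may assume that the image of $\rb$ contains $U(k)$.

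Choose the set-theoretic lift $s$ with values in $B(W_2)$. Then all the cochains \eqref{cochains} take values in the submodule $\{X:\omega(Xe_1,e_1)=0\}$, which is the annihilator of $ke_1^2$. So $o$ kills the image of $H^1(\Gamma_S,ke_1^2(1))$. By Lemma \ref{nilclasses}, this image contains $\Hn$.
\end{proof}

\begin{Remark}\label{compare}
In \cite{Ray}, $\kappa$ is a power of $\chi$ times a character of finite order. The torus part of $\rb|_{\Gamma_p}$ then has a lift of strictly dominant weight and similitude $\kappa$. By local duality, the second half of (R7) says that the nilradical of $\bar{\mathfrak b}$ has vanishing $H^2$ at $p$. So this lift extends to $B(W)$, and Theorem \ref{borel} applies.

Ray also imposes the conditions of (R6) on his lift. Under his hypotheses $H^1(\Gal(K_0/\Q),\gb(1))=0$ \cite[\S4]{Ray}, so Theorem \ref{main} allows any choice of local lifts. The $W$-points of a condition as in (R6) form a conjugation-stable manifold of dimension $d$. Using it in the proof of Lemma \ref{balanced} recovers that conclusion too.
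\end{Remark}

\section{Examples That Do Not Lift}\label{examples}

We prove Theorem \ref{counter}. Let $p\geq17$ and $F=\Q$. Consider the $14$-dimensional $\F_p[t]$-module
\[M=(\F_p[t]/t^7)f_1\oplus(\F_p[t]/t^5)f_2\oplus(\F_p[t]/t^2)f_3.\]
Let $M_0$ be the submodule generated by
\[v_1=t^2f_1+tf_2+f_3,\qquad v_2=t^3f_2+tf_3.\]
This pair is modelled on Birkhoff's family of subgroups \cite{Bir}. Put $\mathfrak m=\Hom_{\F_p}(M/M_0,M_0)$, a subspace of $\End_{\F_p}(M)$ in which all products are zero.

\begin{Lemma}\label{ungraded}
There is $A\in\End_{\F_p}(M)$ with $[t,A]\in\mathfrak m$ and $\tr(At)=-1$.
\end{Lemma}
\begin{proof}
Let $\xi_{i,r}$ be the coordinate function of $t^rf_i$, and put
\[\eta_1=\xi_{2,1}-\xi_{3,0},\qquad\eta_2=\xi_{1,4}-\xi_{1,3}-\xi_{2,3}+\xi_{3,1}.\]
Both vanish on all $t^rv_1$ and $t^rv_2$, so $z=v_1\otimes\eta_1+v_2\otimes\eta_2$ lies in $\mathfrak m$. Let $\phi$ commute with $t$, and put $u_i=\phi(f_i)$. Then
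\[\tr(\phi z)=\eta_1(\phi v_1)+\eta_2(\phi v_2)=(\xi_{1,1}-\xi_{1,0})(u_2)+(\xi_{1,3}-\xi_{1,2}+\xi_{2,1}-\xi_{2,2})(u_3).\]
This is zero, since $t^5u_2=0$ and $t^2u_3=0$. Hence $z=[t,A]$ for some $A$. The operator $D(t^rf_i)=rt^rf_i$ satisfies $[D,t]=t$, so
\[\tr(At)=\tr(Dz)=\eta_1(Dv_1)+\eta_2(Dv_2)=1+(-3+1)=-1.\qedhere\]
\end{proof}

Let $g=\exp t$, and let the group $C=\langle g\rangle$ of order $p$ act on $\End(M)$ by conjugation. We denote this action by a dot. Since $(\ad t)^{13}=0$, the norm element $(g-1)^{p-1}$ of $\F_p[C]$ acts as zero. Let $\pi$ be a projector on $M$ with kernel $M_0$. Then $(g-1)\cdot A$ and $(g-1)\cdot\pi$ lie in $\mathfrak m$. Moreover $z\pi=z$ and $\pi z=0$ for $z\in\mathfrak m$.

Choose a prime $\ell$ that splits completely in $\Q(\mu_p,p^{1/p})$ but not in $\Q(\mu_{p^2})$. Let $E\subset\Q(\mu_\ell)$ be the subfield of degree $p$. It is totally ramified at $\ell$, and $p$ splits in it. Identify $\Gal(E/\Q)$ with $C$, writing $\gamma\mapsto g^{x(\gamma)}$. The norm of $1-\zeta_\ell$ to $E$ is a unit away from $\ell$ and has norm $\ell$ over $\Q$. By Shapiro's lemma its Kummer class is represented by a cocycle
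\[u\in Z^1(\Gamma,\F_p[C](1)),\]
unramified outside $p\ell$. If $\varepsilon$ is the augmentation, $\varepsilon\circ u$ represents the Kummer class of $\ell$. On $M\oplus M$ define
\[\bar r(\gamma)=\begin{pmatrix}1&0\\ Y(\gamma)&1\end{pmatrix}\begin{pmatrix}g^{x(\gamma)}&0\\0&\bar\chi(\gamma)g^{x(\gamma)}\end{pmatrix},\qquad Y(\gamma)=(1-g)u(\gamma)\cdot\pi\in\mathfrak m.\]
This is a representation of dimension $28$, triangular in a suitable basis. It preserves $M_0\oplus M_0$, and $Y$ acts as zero on this subspace and on the quotient. Let $\mathfrak u$ be the space of endomorphisms that kill $M_0\oplus M_0$ and take values in it. Then
\[c(\gamma)=\begin{pmatrix}0&(g^{x(\gamma)}-1)\cdot A\\0&0\end{pmatrix}\]
is a cocycle with values in $\mathfrak u(1)$.

\begin{Lemma}\label{cyclic}
If $\bar\chi(\gamma)=1$ and $x(\gamma)\neq0$, then $(\bar r(\gamma)-1)^7=0$, and there is $A_\gamma\in\End(M\oplus M)$ with
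\[c(\gamma)=(\gamma-1)A_\gamma,\qquad\tr(A_\gamma\log\bar r(\gamma))=-\varepsilon(u(\gamma)).\]
\end{Lemma}
\begin{proof}
Put $x=x(\gamma)$ and write $(1-g)u(\gamma)=(1-g^x)u'$. Then $s=\varepsilon(u')$ satisfies $xs=\varepsilon(u(\gamma))$, and $u'\cdot\pi\in s\pi+\mathfrak m$. For $J=\left(\begin{smallmatrix}1&0\\u'\cdot\pi&1\end{smallmatrix}\right)$ and $z\in\mathfrak m$ we have
\[J^{-1}\bar r(\gamma)J=\begin{pmatrix}g^x&0\\0&g^x\end{pmatrix},\qquad J^{-1}\begin{pmatrix}0&z\\0&0\end{pmatrix}J=\begin{pmatrix}sz&z\\0&0\end{pmatrix}.\]
Take $A_\gamma=J\left(\begin{smallmatrix}sA&A\\0&0\end{smallmatrix}\right)J^{-1}$. The trace in question is $xs\tr(At)$.
\end{proof}

\begin{Prop}\label{nolift}
The representation $\bar r$ has no lift to $\GL_{28}(W(k)/p^2)$.
\end{Prop}
\begin{proof}
Suppose that $r$ is a lift, and extend scalars to $k$. Fix a direct summand lifting $M_0\oplus M_0$, and a set-theoretic lift $s$ of $\bar r$ that preserves it. Write $r=(1+ph)s$. The image $\bar h$ of $h$ in $\End(M\oplus M)/\mathfrak u^\perp$ is a cocycle and does not depend on $s$. We shall show that
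\[\tr(c\cup\bar h)\in H^2(\Gamma,k(1))\]
is locally nonzero at exactly one place. This contradicts reciprocity.

At $p$ the cocycle $c$ vanishes, since $p$ splits in $E$. The real place contributes nothing. Let $v\nmid p\ell$. On $\Gamma_v$ we can take $s$ to be an unramified homomorphism, so that $h$ itself is a cocycle. By Lemma \ref{cyclic}, $c$ is a coboundary in $\End(M\oplus M)(1)$ on the subgroup generated by $\sigma_v^{p-1}$ and inertia. (If $x(\sigma_v)=0$, it is zero there.) This subgroup has index prime to $p$, so $c$ is a coboundary on $\Gamma_v$. Hence the cup product vanishes at $v$.

At $\ell$ everything factors through the maximal pro-$p$ quotient of $\Gamma_\ell$, generated by $\sigma,\tau$ with $\sigma\tau=\tau^\ell\sigma$. We have $x(\tau)\neq0$ and $\varepsilon(u(\tau))\neq0$, and we choose $\sigma$ with $x(\sigma)=0$. Applying $u$ to the relation shows that $(1-g)u(\sigma)$ is a multiple of the norm element. So $\bar r(\sigma)=1$ and $c(\sigma)=0$. Write $r(\sigma)=1+pZ$. Since $(r(\tau)-1)^{14}=0$, the binomial theorem gives $r(\tau)^p=1+p\log\bar r(\tau)$. The relation now yields
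\begin{equation}\label{frobenius}
Z-\tau Z=\tfrac{\ell-1}{p}\log\bar r(\tau).
\end{equation}

Consider the central extension defined by the $2$-cocycle $\tr(c(\gamma)\,\gamma\bar h(\gamma'))$. Lifts of $\sigma$ and $\tau$ to it fail to satisfy the relation by
\[\sum_{i=0}^{\ell-1}\tr\bigl(c(\tau^i)\,\tau^i\bar h(\tau)\bigr)+\tr\bigl(c(\tau)\,\tau Z\bigr).\]
This does not depend on the lifts, as $\ell\equiv1\pmod p$. The first sum equals $-\tr(\sum_ic(\tau^{-i})\bar h(\tau))$, which is zero because the norm element kills $A$. By Lemma \ref{cyclic} and \eqref{frobenius}, the last term is
\[\tr\bigl(A_\tau(Z-\tau Z)\bigr)=-\tfrac{\ell-1}{p}\,\varepsilon(u(\tau))\neq0.\]
So the class at $\ell$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Proposition \ref{nolift} is the first assertion. For $n\geq28$, put $\bar r_n=\bar r\oplus1^{n-28}$. Choose a stable flag that runs through the second copy of $M$, then the first, then the trivial summands. The representation
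\[\rb=\bar r_n\oplus\bar r_n^\vee(1)\]
takes values in $B(\F_p)$. It has similitude $\bar\chi$, so it is odd. The obstruction to lifting a direct sum modulo $p^2$ has the obstructions of the summands as its diagonal blocks. Hence $\rb$ does not lift modulo $p^2$, even in $\GL_{2n}$.

Take $\kappa=\chi$. Corollary \ref{corner} gives local lifts away from $p$. On $\Gamma_p$, the only off-diagonal entries of $\bar r_n$ are those of $Y$, and they are Kummer cocycles of units. Let $\eta$ be the product of $\chi^{p(p-1)}$ and the unramified character sending Frobenius to $1+p$. We claim that for $i\neq0$ the image of
\[H^1(\Gamma_p,\Z_p(\chi\eta^i))\to H^1(\Gamma_p,\F_p(1))\]
is the line of unit classes. The source has positive rank, so the image is nonzero. With $a=1+v_p(i)$, the character $\eta^i$ is trivial modulo $p^a$, and is unramified and nontrivial modulo $p^{a+1}$. Kummer classes lift from $\mu_{p^a}$ to $\mu_{p^{a+1}}$. So a class in the image has zero cup product with a nontrivial unramified character, and is a unit class. This proves the claim.

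Now lift the $i$-th diagonal character of $\bar r_n$ to $\chi\eta^{n+1-i}$ for $i\leq14$, and to $\eta^{n+1-i}$ for $i>14$. By the claim, each entry of $Y$ lifts. We obtain a triangular lift $r_p$ of $\bar r_n|_{\Gamma_p}$ in which the exponents of $\chi$ are positive and strictly decreasing. Then $r_p\oplus r_p^\vee(1)$ is an ordinary lift of $\rb|_{\Gamma_p}$.
\end{proof}

\end{document}
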